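\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\OO}{\mathcal O}
\newcommand{\N}{\mathrm N}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fc}{\mathfrak c}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{On the Karatsuba divisor problem for number fields and elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every number field the shifted primes $\pi+a$ have the mean values predicted by local densities, both for multiplicative functions of divisor type and for arbitrary bounded functions of the large prime factors. This gives an asymptotic formula for $\sum 1/\tau(\pi+a)$. For an elliptic curve $E/\mathbb Q$ with complex multiplication it gives, unconditionally, all real moments of $\tau(\#E(\mathbb F_p))$, cancellation in $\sum\mu(\#E(\mathbb F_p))$, and Dickman's law for $\#E(\mathbb F_p)$.

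Bibliography: 21 titles.
\end{abstract}

\section*{Introduction}

Karatsuba's divisor problem, which dates from 2004, concerns the behaviour of
$$
\Phi_a(x)=\sum_{p\le x}\frac1{\tau(p+a)} .
$$
Unlike the Titchmarsh sum $\sum\tau(p+a)$, it cannot be reduced to primes in progressions with moduli up to $\sqrt x$, because it depends on all the large prime factors of $p+a$. Iudelevich \cite{Iu} proved that $\Phi_a(x)\ll x(\ln x)^{-3/2}$, with an explicit constant. Gabdullin, Konyagin and Iudelevich \cite{GKI} showed that this is the true order for $a=-1$.

The large prime factors of shifted primes became accessible in 2026. The Poisson--Dirichlet law for $p-1$ was proved in \cite{OA}, and L\"u, Wang and Wu \cite{LWW} obtained cancellation in $\sum\mu(p+2)$; see also \cite{Li}. Hughes \cite[Theorem 7]{Hu} compared $\sum f(p+a)$ with a sum over sifted integers for divisor-bounded multiplicative $f$. His theorem reduces Karatsuba's problem over $\mathbb Q$ to a classical computation.

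The number $p-1$ is the order of the multiplicative group modulo $p$. The same questions arise for the orders $N_p=\#E(\mathbb F_p)$ of an elliptic curve, whose factorization governs the elliptic curve factoring method. For curves with complex multiplication, sieve methods give almost prime values of $N_p$ (see \cite{Co}, \cite{IJ}), and Pollack \cite{Po} treated the analogue of the Titchmarsh problem. Dickman's law for $N_p$ was derived by Barbulescu and Jouve \cite{BJ} from the Elliott--Halberstam conjecture for quadratic fields. We remove this hypothesis and solve Karatsuba's problem for these curves. Below, $p$ runs over primes of good reduction.

\begin{theorem}\label{t1}
Let $E/\mathbb Q$ be an elliptic curve with complex multiplication.

{\rm(a)} Let $f$ be multiplicative, with $0<f\le\tau^C$ and $f(p)=\kappa$ for all primes $p$. Then $\sum_{p\le x}f(N_p)\sim C(E,f)\,x(\ln x)^{\kappa-2}$, where $C(E,f)>0$. In particular,
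$$
\sum_{p\le x}\frac1{\tau(N_p)}\sim C(E)\frac{x}{(\ln x)^{3/2}} .
$$

{\rm(b)} The sums $\sum_{p\le x}\mu(N_p)$ and $\sum_{p\le x}(-1)^{\Omega(N_p)}$ are $o(x/\ln x)$.

{\rm(c)} For a random prime $p\le x$, the logarithms of the prime factors of $N_p$, taken in decreasing order and divided by $\ln x$, converge in law to the Poisson--Dirichlet distribution with parameter $1$. In particular, the proportion of $p\le x$ for which $N_p$ is $x^{1/u}$-smooth tends to the value of Dickman's function at $u$.
\end{theorem}

For half of the primes $N_p=p+1$, and the results quoted above apply. For the other half, $N_p$ is the norm of a shifted prime in a quadratic field. We shall treat shifted primes in an arbitrary number field.

Let $K$ have degree $d$ and ring of integers $\OO$, and let $c_K$ be the residue of $\zeta_K$ at $1$. Put $V=K\otimes\mathbb R$, with the volume for which $\OO$ has covolume $1$. We write $\N$ for the absolute norm. The functions $\tau,\mu,\varphi,\omega,\Lambda$ are defined on ideals, and hence on elements. The letter $\pi$ denotes a generator of a prime ideal, and $a\in\OO\setminus\{0\}$ is fixed.

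\begin{theorem}\label{t2}
Let $\mathcal R\subset V^\times$ be a compact Jordan measurable set of positive volume. Then
$$
\sum_{\pi\in X\mathcal R}\frac1{\tau(\pi+a)}\sim
\frac{\vol(\mathcal R)\,X^d}{\Gamma(1/2)\,(c_Kd\ln X)^{3/2}}
\prod_{\fp}\sqrt{\frac{\N\fp}{\N\fp-1}}\;b_\fp ,
$$
where $b_\fp=1$ for $\fp\mid a$, and $b_\fp=\N\fp\ln\frac{\N\fp}{\N\fp-1}-\frac1{\N\fp-1}$ otherwise.
\end{theorem}

For $K=\mathbb Q$ and $a=1$ the constant is a quarter of the one in the upper bound of \cite{Iu}.

Both theorems follow from a general comparison. Fix a positive integer $q_0$ divisible by $2a$ and a class $n_0$ with $(n_0-a,q_0)=1$. Let $c_\fq(n)$ be the Ramanujan sum modulo $\fq$, and put
\begin{gather*}
\Lambda_Q(n)=\frac1{c_K}\sum_{\N\fq\le Q}\frac{\mu(\fq)}{\varphi(\fq)}c_\fq(n),\\
\Sg(n)=\frac{\N q_0}{c_K\varphi(q_0)}\prod_{\fp\nmid q_0}\Bigl(1-\frac1{(\N\fp-1)^2}\Bigr)\prod_{\fp\mid n,\ \fp\nmid q_0}\frac{\N\fp-1}{\N\fp-2}.
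\end{gather*}

\begin{theorem}\label{t3}
Fix $\kappa>0$, a weight $w\in C_c^\infty(V^\times)$, and a multiplicative function $g$ on $\mathbb N$ with $g(p)=\kappa$ and $0\le g\le\tau^C$. There are $\delta,B>0$, depending only on $K$ and $\kappa$, with the following property. Put $L=\ln X$ and $Q=L^B$. Suppose that $F\colon\OO\setminus\{0\}\to\mathbb C$ satisfies $|F(n)|\le g(\N n)$, and that for some numbers $|z_\pi|\le\kappa$ we have
$$
F(\pi n)=z_\pi F(n)
$$
whenever $\N\pi\le e^{\sqrt L}$ is a prime not dividing $\N n$. Then, uniformly in $F$,
$$
\sum_{n\equiv n_0\ (q_0)}w\Bigl(\frac nX\Bigr)F(n)\bigl(\Lambda(n-a)-\Lambda_Q(n-a)\bigr)\ll X^dL^{\kappa-1-\delta}.
$$
If $z_\pi$ does not depend on $\pi$, then $\Lambda_Q(n-a)$ may be replaced by $\Sg(n)$.
\end{theorem}

The natural size of the sum is $X^dL^{\kappa-1}$. With $\kappa=1$ the theorem covers all multiplicative functions bounded by $1$, and all bounded functions of the prime factors of norm greater than $e^{\sqrt L}$. We claim no novelty for $K=\mathbb Q$, where \cite{Hu} gives a better exponent $\delta$. The implied constants are ineffective. The method says nothing about curves without complex multiplication, or about prime values of $N_p$.

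The proof goes as follows. Almost every $n$ has the form $bh$, where $b$ is a product of $k$ small primes. We open $\Lambda(bh-a)$ as a bilinear form and apply Cauchy's inequality in $h$. This leads to the equation $bml'-b'm'l=a(b'-b)$, which defines a graph on the vectors $(bm,l)$. Multiplying the first coordinates by many further small primes makes the degree of the graph large. Once the major arcs are removed, a high moment shows that the resulting quadratic form is small.

This plan, including the lists of extra primes, the removal of degenerate vertices and the passage to an independent model, comes from \cite{OA} and was developed in \cite{LWW}, \cite{Li}, \cite{Hu}. It descends from the work of Tao \cite{Ta}, Helfgott and Radziwi\l\l\ \cite{HR}, and Pilatte \cite{Pi}. Hughes bounds the moment by a tensor product argument, and Lemma~\ref{l6} is of that kind. The major arcs are treated after Matom\"aki and Radziwi\l\l\ \cite{MR}. No result of these papers is assumed. To work over any field, we sift the bilinear form, so that all vectors are unimodular whatever the class group, and we discard the range where its two factors are nearly equal. The moment then reduces to elementary counting of lattice points.

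\section{Auxiliary results}

Throughout, $L=\ln X$ is large, and $L^{-\infty}$ denotes a quantity that is $O(L^{-B})$ for every fixed $B$. For $y\in V$ let $|y|=\max_\sigma|\sigma y|$, where $\sigma$ runs over the embeddings, and let $\|y\|$ be the distance from $y$ to $\OO$. The notation $y\asymp Z$ means that $|\sigma y|\asymp Z$ for every $\sigma$. An integral basis beginning with $1$ identifies $\OO$ with $\mathbb Z^d$, and its characters with $t\mapsto e(\theta\cdot t)$, $\theta\in\mathbb T^d$. We use the following facts.

(i) An ideal has $O(1)$ generators $n\asymp Z$. Hence the usual moment bounds for divisor functions hold for such $n$.

(ii) An ideal $\fd$ has a $\mathbb Z$-basis of size $O(\N\fd^{1/d})$. In particular it has $O(Z^d/\N\fd)$ non-zero elements with $|n|\le Z$.

(iii) A subset of $[-Z,Z]^n$ given by a Boolean combination of $\Theta$ quadratic inequalities contains $q^{-n}\vol+O(\Theta Z^{n-1})$ integer points of each class modulo $q$. Indeed, it meets each line in $O(\Theta)$ intervals, so sums can be replaced by integrals one variable at a time.

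Put
$$
z=\exp\bigl(L/(\ln L)^3\bigr),\qquad r=(\ln L)^2 .
$$
Let $\omega_z$ count the prime factors of norm at most $z$, and let $\vartheta$ be the indicator of the ideals with $\omega_z=0$.

Fix a small box $\mathcal D$, in polar coordinates, around $1\in V$. Let $\mathcal P_j$ be the set of $\pi\in2^j\mathcal D$ with prime norm. If $\mathcal D$ is small enough, no two elements of $\bigcup\mathcal P_j$ are associated. By Mitsui's prime number theorem \cite{Mi}, $|\mathcal P_j|\asymp2^{dj}/j$. By the same theorem, the elements of $\mathcal P_j$ in any polar box are equally distributed among the reduced classes modulo $\fq$, with error $O(2^{dj}e^{-c\sqrt j})$, when $\N\fq\le j^{O(1)}$.

Let $k\ge100$ be a fixed multiple of $4$. In this section we fix integers $L^{1/(2k)}\le j_1<\dots<j_k\le L^{1/k}$. Let $\mathcal B$ be the set of products $b=\pi_1\cdots\pi_k$ with $\pi_i\in\mathcal P_{j_i}$. Thus $b\asymp Y=2^{j_1+\dots+j_k}$ and $1/\N\pi_i=L^{-\infty}$. For arbitrary $|\xi(b)|\le1$ put
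$$
\Sigma(G)=\sum_{h\asymp X/Y}\Bigl|\sum_{b\in\mathcal B}\xi(b)G(bh-a)\Bigr|^2 .
$$
If $|G|\le\tau^C$, then Cauchy's inequality gives
\begin{equation}\label{triv}
\Sigma(G)\ll Y^d\sum_{n\asymp X}|G(n)|^2\tau(n+a)\ll(XY)^dL^{O(1)} .
\end{equation}

The characters of $V^\times$ are $\chi(y)=\prod_v|y_v|^{it_v}(y_v/|y_v|)^{k_v}$, and we put $|\chi|=\max(|t_v|,|k_v|)$. The set $|\chi|\le Z$ has Haar measure $\asymp Z^d$. In the next two lemmas $\psi\in C_c^\infty(V^\times)$ and $\varepsilon>0$ are fixed, and $X^\varepsilon\le M\le X$.

\begin{lemma}\label{l1}
Let $\fc$ be a fixed ideal. Put $\alpha(m)=(\mu\vartheta)(m\fc^{-1})\psi(m/M)$ for $m\in\fc$, and $\alpha(m)=0$ otherwise. For $q\le L^{O(1)}$, $|\chi|\le X^2$ and any $m_1$,
$$
\sum_{m\equiv m_1\ (q)}\alpha(m)\chi(m)\ll M^dL^{-\infty}.
$$
\end{lemma}

\begin{proof}
Let $\eta$ be a Hecke character modulo $q$ with archimedean parameters at most $Z$. Coleman \cite{Cl} proved that its $L$-function $\zeta(s,\eta)$ has no zero with
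$$
\operatorname{Re}s\ge1-\frac{c}{\max\{\ln q,(\ln Z)^{2/3}(\ln\ln Z)^{1/3}\}},\qquad|\operatorname{Im}s|\le Z,
$$
apart from a possible exceptional zero, which satisfies Siegel's bound (see \cite{Mi}). For $Z=X^4$ there is thus no zero with $\operatorname{Re}s\ge1-L^{-3/4}$. Apply the Borel--Carath\'eodory and three circles theorems to $\ln\zeta(s,\eta)$ on discs centred on the line $\operatorname{Re}s=1+L^{-3/4}$, after removing a pole if there is one. This gives
\begin{equation}\label{ser}
\sum_\fm\frac{(\mu\vartheta\eta)(\fm)}{\N\fm^s}=\frac1{\zeta(s,\eta)}\prod_{\N\fp\le z}\Bigl(1-\frac{\eta(\fp)}{\N\fp^s}\Bigr)^{-1}\ll L^{O(1)}
\end{equation}
for $\operatorname{Re}s\ge1-1/\ln z$ and $|\operatorname{Im}s|\le X^3$.

Split the sum in the lemma into classes modulo $q\fc$. Detect each class by characters of $(\OO/q)^\times$, and the condition that $\fm\fc$ is principal by class group characters. Expand the sum over the generators of $\fm\fc$ in a Fourier series on the compact group $\{\N y=1\}/\OO^\times$, and apply Mellin inversion to the norm. We obtain integrals of the series \eqref{ser}, with weights that decay rapidly in the distance of the archimedean parameters from those of $\chi$. Moving to $\operatorname{Re}s=1-1/\ln z$ gains the factor $M^{-d/\ln z}=L^{-\infty}$.
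\end{proof}

\begin{lemma}\label{l2}
There is $c>0$ such that, for $|\chi|\le2X^2$,
$$
\sum_m\psi(m/M)\chi(m)\ll M^d\bigl((1+|\chi|)^{-2d}+X^{-c}\bigr).
$$
\end{lemma}

\begin{proof}
For $|\chi|\le M^{1/2}$ this follows from Poisson summation. Otherwise choose a bounded integer $n\ge2$ with $\lambda=|\chi|M^{-n}\in[M^{-3/2},M^{-1/2}]$. Locally the phase of $\chi(m)$ is $\sum_\sigma t_\sigma\ln\sigma m$, where $\max|t_\sigma|\asymp|\chi|$. Its $n$-th derivative in the direction $1\in V$ is $\lambda h(m/M)$, where $h(y)$ is a constant multiple of $|\chi|^{-1}\sum t_\sigma(\sigma y)^{-n}$. On the support of $\psi$ the gradient of $h$ has size $\asymp1$ and the second derivatives are bounded.

Cut this support into cubes of side $M^{-1/10}$. On all but a proportion $O(M^{-1/10})$ of them, $|h|$ exceeds $M^{-1/10}$ and varies by at most a factor $2$. There, on segments of length $O(M^{9/10})$ in the direction $1$, the $n$-th derivative lies between $M^{-8/5}$ and $O(M^{-1/2})$. Van der Corput's test \cite[Theorem 5.13]{Ti} saves a power of $M$.
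\end{proof}

We call $G(n)=\sum_{ml=n}\alpha(m)\beta(l)$ \emph{bilinear} if the following conditions hold.
\begin{itemize}
\item $\alpha$ is as in Lemma \ref{l1} with $M=M_1$.
\item $|\beta|\le1$, and $\beta$ is supported on the $l\asymp M_2$ with $l\in\fc'$ and $\vartheta(l\fc'^{-1})=1$. Here $\fc'$ is a fixed ideal coprime to $\fc$.
\item $M_1M_2=X$ and $M_1,M_2\ge X^\varepsilon$.
\end{itemize}

\begin{lemma}\label{l3}
Let $G$ be bilinear, and put $\mathcal E(\theta)=\sum_{b,n}\overline{\xi(b)}G(n)e(\theta\cdot b(n+a))$. If $B$ is fixed and $\theta_0\in\mathbb T^d$ has order $q\le L^B$, then
$$
\int_{|\theta-\theta_0|\le L^B/Y}|\mathcal E(\theta)|^2\,d\theta\ll(XY)^dL^{-\infty}.
$$
\end{lemma}

\begin{proof}
Write $\widetilde c(\chi)=\sum c(u)\chi(u)$ and $d_Z\chi=(1+|\chi|/Z)^{-4d}d\chi$. Non-zero integers with $|u|\ll Z$ are $\gg1/Z$ apart in the group $V^\times$. For $c$ supported on them we therefore have the mean value inequality
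\begin{equation}\label{mv}
\int|\widetilde c(\chi)|^2\,d_Z\chi\ll Z^d\sum|c(u)|^2 .
\end{equation}
If $c$ is supported on $u\asymp U$, then for any $Z\ge1$
\begin{equation}\label{gal}
\int_{|v|\le Z/U}\Bigl|\sum c(u)e(v\cdot u)\Bigr|^2dv\ll U^{-d}\int|\widetilde c(\chi)|^2\,d_Z\chi .
\end{equation}
To see this, rescale to $U=1$ and test $c$ against a function of $L^2$-norm $1$ with spectrum in $|v|\le Z$. Multiply it by a fixed cutoff and call the result $h$. The derivatives of $h$ of order $n$ have norm $O(Z^n)$, so $\int|\widetilde h|^2(1+|\chi|/Z)^{4d}d\chi\ll1$. Mellin inversion and Cauchy's inequality give \eqref{gal}.

In proving the lemma we may lose any fixed power of $L$. Write $\theta=\theta_0+v$ and fix the classes of $b,m,l$ modulo $q$. Cut the range of $v$ into cubes of side $1/Y$, and separate the variables in $e(v\cdot ab)$ by Taylor's formula about the centre of each cube. By \eqref{gal}, with $Z=XL^B$, it is enough to show that
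$$
\int|\widetilde\xi\,\widetilde\alpha\,\widetilde\beta|^2\,d_Z\chi\ll(XY)^{2d}L^{-\infty}
$$
for arbitrary $|\xi|\le1$, with $\alpha$ and $\beta$ restricted to their classes.

The range $|\chi|>X^2$ is trivial. Fix a large $B'$. By \eqref{mv}, the set where $|\widetilde\xi|\le Y^dL^{-B'}$ contributes $\ll(XY)^{2d}L^{dB+3-2B'}$. Let $\mathcal T$ be the remaining set. Apply \eqref{mv} to $\widetilde\xi^{\,n}$ with $n=\lceil2L/\ln Y\rceil$. Its coefficients are at most $n!^k$, so $\mathcal T$ has measure at most $\exp(O(n\ln L))=X^{o(1)}$. Choose $\psi\ge0$ with $\psi(l/M_2)\ge1$ on the support of $\beta$. Duality and Lemma \ref{l2} give
$$
\int_{\mathcal T}|\widetilde\beta|^2d\chi\le\sum_l|\beta(l)|^2\,\sup_{\chi\in\mathcal T}\int_{\mathcal T}\Bigl|\sum_l\psi\Bigl(\frac l{M_2}\Bigr)\chi\overline{\chi'}(l)\Bigr|d\chi'\ll M_2^{2d}.
$$
On $\mathcal T$ we have $\widetilde\xi\ll Y^d$, and $\widetilde\alpha\ll M_1^dL^{-\infty}$ by Lemma \ref{l1}. Since $B'$ is arbitrary, the lemma follows.
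\end{proof}

We turn to the minor arcs. Fix $A\ge1$ and put $H_0=L^{2A+1}$, $H=H_0^{d+1}$. From now on $k$ is so large in terms of $A$ and $d$ that
\begin{equation}\label{kk}
H^{d+1}L^{2-k/16}\le L^{-2A}.
\end{equation}
Let $\Psi$ be the uniform probability measure on the integer points of the cube $[-Y/H^2,Y/H^2]^d$. Put
$$
\MM(t)=\Psi(t)\sum_{\operatorname{ord}\theta_0\le H}e(\theta_0\cdot t),\qquad\KK(t)=\mathbf 1_{t=0}-\MM(t).
$$
The function $\KK$ is real, even and supported on $|t|\ll Y$. We have $\sum|\KK(t)|\ll H^{d+1}$ and $\MM\ll H^{3d+1}Y^{-d}$. The points $\theta_0$ are $H^{-2}$-separated, and $\widehat\Psi(v)\ll H^2/(Y|v|)$. Hence $\widehat\KK\ll1$ everywhere, and $\widehat\KK(\theta)\ll1/H$ if $\theta$ lies within $H/Y$ of some $\theta_0$.

\begin{lemma}\label{l4}
Let $\rho\in V$ satisfy $\|t\rho\|>Y^{-3/4}$ for all $t\in\OO$ with $0<|t|\le Y^{1/4}$. Let $\mathcal X$ be the set of $g=(t,y)\in\OO^2$ with $|t|\ll Y$ and $|t\rho-y|\ll1$. Then, for every $\theta$, the matrix $\widehat\KK(\theta)e(\theta\cdot\det(g,g'))$, $g,g'\in\mathcal X$, has norm $\ll Y^dL^{-A}$.
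\end{lemma}

\begin{proof}
Put $\langle g\rangle=\max(|t|/Y,|t\rho-y|)$, so that $|\det(g,g')|\le2Y\langle g\rangle\langle g'\rangle$. Let $g_1$ be a shortest non-zero vector, and $g_2$ a shortest vector outside $Kg_1$. Minkowski's second theorem gives $\langle g_1\rangle\langle g_2\rangle\ll1/Y$. Thus $t_0=\det(g_1,g_2)$ is non-zero and bounded. Replacing $g_2$ by a bounded multiple, we may assume that $t_0\in\mathbb N$.

Put $U_i=1/\langle g_i\rangle$. Then $U_1U_2\asymp Y$ and $U_2\le U_1\le Y^{3/4}$, so $U_1,U_2\gg Y^{1/4}$. By Cramer's rule, $\mathcal X$ is covered by $O(1)$ translates of the set of $x_1g_1+x_2g_2$, where $x_i\in\OO$ runs over a cube of side $O(U_i)$. In particular $|\mathcal X|\ll Y^d$. Between two translates, the matrix $e(\theta\cdot\det)$ equals $e(t_0\theta\cdot(x_1x_2'-x_2x_1'))$, up to diagonal factors of modulus $1$.

For each $i\le d$ choose a reduced fraction with $|t_0\theta_i-r_i/q_i|\le H_0/(q_iY)$ and $q_i\le Y/H_0$. If all $q_i\le H_0$, then $\theta$ lies within $H/Y$ of a point of order at most $H$. In that case $\widehat\KK(\theta)\ll1/H$, which suffices.

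Suppose that $q_i>H_0$. Fix all coordinates except the $i$-th one of $x_1$ and the first one of $x_2'$. This cuts the matrix into blocks equivalent to $e(t_0\theta_inn')$, with $|n|\ll U_1$ and $|n'|\ll U_2$. Vinogradov's bilinear estimate \cite[\S13.5]{IK} improves the trivial bound for the norm of each block by the factor
$$
\Bigl(\frac1{q_i}+\frac1{U_1}+\frac1{U_2}+\frac{q_i}Y\Bigr)^{1/2}L^{1/2}\ll L^{-A}.
$$
The same saving follows for the whole matrix.
\end{proof}

We now define the graph. Put
$$
J=\lceil L^{1/4}\rceil,\qquad R=\lceil L^{1/4+2/k}\rceil,\qquad W=e^R .
$$
A \emph{list} $\mathbf p$ is a $k\times J$ array whose $i$-th row consists of distinct elements of $\mathcal P_{j_i}$. Let $\Pi$ be the product of its entries. Both $|\Pi|$ and the number of lists are $W^{o(1)}$. A \emph{slot} $\mathbf j$ is a choice of one place in each row. It gives a factorization $\Pi=D_{\mathbf j}b$, where $b\in\mathcal B$ is the product of the chosen entries.

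Fix $M>0$ and a $V$-linear form $\ell\colon V^2\to V$. A vector $u\in\OO^2$ is \emph{unimodular} if $\det(u,u^*)=1$ for some $u^*\in\OO^2$. A \emph{state} is a pair $s=(u,\mathbf p)$, with $u$ unimodular, such that
$$
C_1^{-1}M\le|\sigma(\ell(u)/\Pi)|\le C_1M\quad\text{for all }\sigma,
$$
where $C_1$ is a large constant. Put $\rho=\ell(u^*)/\ell(u)$; its class in $V/\OO$ does not depend on $u^*$.

Two states are \emph{adjacent} if their lists differ in exactly the $k$ places of a slot and $t=\det(u,u')/D\in\OO$, where $\Pi=Db$ and $\Pi'=Db'$. Note that $b'$ is then coprime to $\Pi$. For adjacent states put
$$
T(s,s')=J^{-k}\,\overline{\xi(b)}\xi(b')\,\KK\bigl(t+a(b-b')\bigr),
$$
and put $T(s,s')=0$ otherwise. The matrix $T$ is Hermitian. If $T(s,s')\ne0$, then $|t|\ll Y$ and $\ell(u')/\ell(u)\asymp1$. Hence
\begin{equation}\label{nb}
u'=Dt\,u^*-yu,\qquad y\in\OO,\qquad|Dt\rho-y|\ll1 .
\end{equation}
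So there are $O(1)$ vectors $u'$ for given $s$, $\mathbf j$ and $t$.

For $I\subset\{1,\dots,k\}$ put $Y_I=\prod_{i\in I}2^{j_i}$. Let $\mathcal Z_I$ be the set of numbers $D_{\mathbf j}b_2$, where $\mathbf j$ is a slot and $b_2\in\prod_{i\notin I}\mathcal P_{j_i}$ is coprime to $\Pi$. Such a number determines $\mathbf j$ and $b_2$. We call a state \emph{good} if it satisfies the following two conditions.

(G1) $\|D_{\mathbf j}t\rho\|>Y^{-3/4}$ for every slot and every $t\in\OO$ with $0<|t|\le Y^{1/4}$.

(G2) For every non-empty proper subset $I$, the number of ordered pairs $v\ne v'$ in $\mathcal Z_I$ with $\|a(v-v')\rho\|\le L/Y_I$ is at most $J^{2k}(Y/Y_I)^{2d}Y_I^{-5d/6}$.

Multiplication by a non-zero integer preserves Haar measure on $V/\OO$. By Markov's inequality, for each list the set of bad $\rho$ has measure
\begin{equation}\label{bad}
\ll J^kY^{-d/2}+\sum_IL^dY_I^{-d/6}=L^{-\infty}.
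\end{equation}
We write $[u]_\pi$ for the image of $u$ in $\mathbb P^1(\OO/\pi)$.

\begin{lemma}\label{l5}
Let $s$ be a good state. Let $S$ be a set of at most $kR$ primes, each carrying a point $\gamma_\pi\in\mathbb P^1(\OO/\pi)$. For $I\subset\{1,\dots,k\}$ put
$$
r_I=\sum_{s'}|T(s,s')|\prod_{i\notin I}\frac1{\N\pi_i'},
$$
where $b'=\pi_1'\cdots\pi_k'$, and $s'$ is subject to $\pi_i'\in S$ and $[u']_{\pi_i'}=\gamma_{\pi_i'}$ for all $i\in I$. Then $r_\varnothing\ll H^{d+1}$, and $r_I\ll L^{2-k/16}$ for $I\ne\varnothing$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{nb}. Let $I\ne\varnothing$. We treat the two parts of $\KK$ separately.

For the part $\MM$, fix $\mathbf j$ and $b'$, and let $\pi=\pi_i'$ with $i\in I$. Two admissible vectors $u',u''$ satisfy $D\pi\mid\det(u',u'')$, and $|\det(u',u'')/D|\ll Y$ by \eqref{nb}. Given $u'$, each value of this determinant leaves $O(1)$ choices of $u''$. So there are $O(Y^d/\N\pi)$ admissible vectors. This part contributes $\ll R^kH^{3d+1}2^{-dj_1}=L^{-\infty}$.

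In the other part $t=a(b'-b)$, that is, $Dt=aDb'-a\Pi$. Let $I_1\subset I$ be non-empty and different from $\{1,\dots,k\}$. Write $b'=b_1b_2$, where $b_1=\prod_{i\in I_1}\pi_i'$, and fix $b_1$. For $\pi\mid b_1$, \eqref{nb} gives $u'\equiv-a\Pi u^*-yu\pmod\pi$, and $a\Pi$ is invertible modulo $\pi$. The conditions $[u']_\pi=\gamma_\pi$ therefore force $y\equiv y_0\pmod{b_1}$, where $y_0$ depends on neither $\mathbf j$ nor $b_2$. Dividing the inequality in \eqref{nb} by $b_1$, we get
$$
\Bigl\|aD_{\mathbf j}b_2\rho-\frac{a\Pi\rho+y_0}{b_1}\Bigr\|\ll\frac1{Y_{I_1}} .
$$
Thus any two admissible pairs $(\mathbf j,b_2)$ are counted in (G2). If their number is $n$, then
\begin{equation}\label{coll}
n(n-1)\le J^{2k}(Y/Y_{I_1})^{2d}Y_{I_1}^{-5d/6}.
\end{equation}
If $I$ is proper, take $I_1=I$. Each pair has weight $\ll J^{-k}(Y/Y_I)^{-d}$, so the contribution is
$$
\ll R^k\bigl((Y/Y_I)^{-d}+Y_I^{-5d/12}\bigr)=L^{-\infty}.
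$$
If $I=\{1,\dots,k\}$, take $I_1=\{i>k/4\}$. Then $Y/Y_{I_1}\le Y_{I_1}^{1/3}$, and \eqref{coll} gives $n\le1$. There are $O(R^{3k/4})$ choices of $b_1$, so the contribution is $\ll R^{3k/4}J^{-k}\ll L^{3/2-k/16}$.
\end{proof}

Given points $\gamma_\pi\in\mathbb P^1(\OO/\pi)$ for all $\pi\in\bigcup\mathcal P_{j_i}$, call a state \emph{open} if $[u]_\pi=\gamma_\pi$ for every $\pi$ in its list. Let $T_{\ell,\gamma}$ be the restriction of $T$ to the good open states, extended by zero.

\begin{lemma}\label{l6}
Let the $\gamma_\pi$ be independent and uniformly distributed. There is a constant $C_2$ such that, for every $\ell$ and $s$,
$$
\mathbb E\,T_{\ell,\gamma}^{2R}(s,s)\le(C_2L^{-A})^{2R}.
$$
\end{lemma}

\begin{proof}
Consider functions $F(s,\gamma)$, defined when $s$ is good and open and vanishing for all but finitely many $s$. Give them the norm $\|F\|^2=\mathbb E\sum_s|F(s,\gamma)|^2$. For a set $S$ of primes, or for their product, put $\nu(S)=\prod_{\pi\in S}(\N\pi+1)^{-1}$.

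For fixed $s$, $F$ is a function of the $\gamma_\pi$ with $\pi\nmid\Pi$. It has an orthogonal expansion $F=\sum_SF_S(s;\gamma_S)$, where $F_S$ depends only on $\gamma_S=(\gamma_\pi)_{\pi\in S}$ and has mean zero in each of these variables. Thus
$$
\|F\|^2=\sum_{s,S,\gamma_S}\nu(\Pi)\nu(S)|F_S(s;\gamma_S)|^2 .
$$
The degree of $F$ is the largest $|S|$ that occurs. An application of $T_{\ell,\gamma}$ introduces conditions at the $k$ primes of $b'$ only, so it raises the degree by at most $k$. The quantity in the lemma is $\|T_{\ell,\gamma}^RF_0\|^2$, where $F_0$ is the indicator of $s$; this has degree $0$ and norm at most $1$. It is therefore enough to prove
\begin{equation}\label{low}
\langle T_{\ell,\gamma}F,F'\rangle\ll L^{-A}\|F\|\,\|F'\|
\end{equation}
for $F,F'$ of degree at most $kR$.

Two adjacent states are both open with probability $\nu(Dbb')$. By orthogonality in the remaining variables, the left side of \eqref{low} is the sum over $I,I'\subset\{1,\dots,k\}$ of
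$$
\sum_{s,s'}T(s,s')\nu(Dbb')\sum_{S,\gamma_S}\nu(S)\,
\overline{F'_{S\cup b'_{I'}}(s;\gamma_S,[u'])}\,F_{S\cup b_I}(s';\gamma_S,[u]).
$$
Here $b_I=\{\pi_i:i\in I\}$, and $S$ contains no prime of $Dbb'$. Apply Cauchy's inequality. The total weight of a given value of $|F'|^2$ is at most its weight in $\|F'\|^2$ times a sum $r_{I'}$ of Lemma \ref{l5}. The same holds for $F$ with $r_I$. By \eqref{kk}, the terms with $I\cup I'\ne\varnothing$ satisfy \eqref{low}.

Let $I=I'=\varnothing$. Fix the slot, the entries of $D$, the pair $S,\gamma_S$, and the common image of $u,u'$ in $\mathbb P^1(\OO/D)$. By Cauchy's inequality it suffices to prove the bound for each such choice. We may drop the condition $(b,b')=1$, since the added terms have row sums $\ll H^{d+1}\sum_{(b,b')\ne1}\nu(b')=L^{-\infty}$. As $\nu(b)\ll Y^{-d}$, it remains to show that the matrix
$$
\KK\bigl(\det(u,u')/D+ab-ab'\bigr),
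$$
indexed by the pairs $(u,b)$ that give good states, has norm $\ll Y^dL^{-A}$.

Choose a linear form $\ell'$ with $\det(u,u')=\ell(u)\ell'(u')-\ell'(u)\ell(u')$. Attach to $u$ the point $DY^2M^2\ell'(u)/\ell(u)$ of $V$. The distance between two such points is $\asymp|\det(u,u')/D|$. Cut $V$ into cubes of side $Y$. Each cube interacts with $O(1)$ others, so it is enough to consider one interacting pair.

Fix a vector $u_0$ occurring in this pair, with invariant $\rho_0$. Every vector that occurs has the form $Dtu_0^*-yu_0$ with $|t|\ll Y$ and $|Dt\rho_0-y|\ll1$. In the coordinates $g=(t,y)$ we have $\det(u,u')/D=\det(g,g')$. By (G1), Lemma \ref{l4} applies with $\rho=D\rho_0$. Write $\KK$ as the integral of its Fourier transform, apply that lemma for each $\theta$, and use Cauchy's inequality and Parseval's identity in $b$ and $b'$. This gives the required bound.
\end{proof}

\begin{lemma}\label{l7}
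Let $G$ be bilinear, with $\max(M_1/M_2,M_2/M_1)\ge W$. Then
$$
\Sigma'=\sum_{(b,b')=1}\overline{\xi(b)}\xi(b')\sum_{n,n'}G(n)\overline{G(n')}\,\KK\bigl(b(n+a)-b'(n'+a)\bigr)\ll(XY)^dL^{-A}.
$$
\end{lemma}

\begin{proof}
Only the sizes and supports of $\alpha$ and $\beta$ are used, so we may assume that $M_2\ge WM_1$. Write $n=ml'$ and $n'=m'l$. In a non-zero term the number $t=bml'-b'm'l$ satisfies $|t|\ll Y$, and $t\ne0$ because $b\nmid b'm'l$. A common prime factor of $m$ and $l$ would divide $t$ and have norm greater than $z$, which is impossible. Hence $(m,l)=(m',l')=1$.

Take $M=M_1$, $\ell(u)=u_1$, and $\gamma_\pi=[(0,1)]_\pi$ for all $\pi$. The open states are those with $u=(\Pi m,l)$, $m\in\OO$. On them put $f(s)=\alpha(m)\overline{\beta(l)}$. Then
$$
\sum_{s,s'}f(s)T(s,s')\overline{f(s')}=\mathcal N\Sigma',
$$
where $\mathcal N$ is the number of ways to fill the places outside a slot while avoiding the primes of $bb'$. Let $\mathcal U$ be $X^d$ times the number of lists. Then $\|f\|_2^2\ll\mathcal U\ll\mathcal N(XY)^d$, and we must bound the quadratic form by $O(\mathcal UL^{-A})$.

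\emph{Removal of the bad states.} Fix $\mathbf p$ and $m$, and let $v$ be the first coordinate of $u^*$, chosen so that $\rho=v/u_1$ lies in the unit cube. We have $vl\equiv-1\pmod{u_1}$ and $|u_1|\le M_2$. So each value of $v$ comes from $O(M_2^d/\N u_1)$ values of $l$.

Fix also $\mathbf j$, $b'$ and $t$. By \eqref{nb}, an open neighbour requires $|Dt\rho-y|\ll1$ and $b'\mid tv-ybm$. Apply (iii) for each $y$ and use \eqref{bad}. The number of such pairs $(v,y)$ with $\rho$ bad is
$$
\ll\N u_1\Bigl(\frac{\N(t,b')}{\N b'}L^{-\infty}+\frac{W^{O(1)}}{M_1}\Bigr),
$$
where $(t,b')$ is the greatest common divisor. Since $a(b'-b)$ is coprime to $b'$, we have $\sum_t|\KK(t+a(b-b'))|\,\N(t,b')\ll H^{3d+1}$. Summing, we find that the terms with $s$ or $s'$ bad contribute $\mathcal UL^{-\infty}$.

\emph{Reduction to a moment.} Put $T_0=T_{\ell,\gamma}$. Along a walk of length $2R$ from $s$, the differences of consecutive slopes $u_2/u_1$ are $O(W^{o(1)}M_1^{-2})$. Hence all vectors of the walk have coordinates $W^{O(1)}$ in the basis $u,u^*$, and only $W^{O(1)}$ states can be reached. The matrix $T_0^{2R}$ is positive semidefinite, so
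$$
2|T_0^{2R}(s,s')|\le T_0^{2R}(s,s)+T_0^{2R}(s',s').
$$
Jensen's inequality now gives
\begin{equation}\label{jen}
\Bigl|\sum_{s,s'}f(s)T_0(s,s')\overline{f(s')}\Bigr|^{2R}\le\|f\|_2^{4R-2}\,W^{O(1)}\sum_{f(s)\ne0}T_0^{2R}(s,s).
\end{equation}

For any linear form $\ell$ and any $\gamma$, put $\Theta_{\mathbf p}(\ell,\gamma)=T_{\ell,\gamma}^{2R}(s_0,s_0)\ge0$, where $s_0=((1,0),\mathbf p)$. This is understood to be zero unless $s_0$ is a good open state. Passing to the basis $u,u^*$ shows that
$$
T_0^{2R}(s,s)=\Theta_{\mathbf p}(\ell,\ker\ell).
$$
Here $\ell$ is now the form with the coprime coefficients $u_1,v$, and $\ker\ell$ is the family of its kernels modulo the primes $\pi$. Each $\ell$ arises from $O((M_2/M_1)^d)$ values of $l$. By positivity we may extend the sum to all $\ell\in\OO^2$ with coprime coefficients and $|\ell|\le WM_1$.

\emph{Passage to the independent model.} Expand $\Theta_{\mathbf p}$ as a sum over closed walks. For $|\ell|\le WM_1$ all their vectors have size $W^{O(1)}$, so there are $W^{O(R)}=X^{o(1)}$ walks. Each contributes a bounded coefficient, independent of $\ell$ and $\gamma$, times two indicators. The first says that its vertices are good states; this is a Boolean combination of $W^{O(1)}$ quadratic inequalities in $\ell\in V^2$. The second prescribes $\gamma_\pi$ for $O(R)$ primes, whose product has norm $X^{o(1)}$.

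Detect the coprimality of the coefficients of $\ell$ by M\"obius inversion. Common divisors of norm greater than $X^c$ give an error $O((WM_1)^{2d}X^{-c})$, and to the others we apply (iii). All values of the kernels have the same local density. So, for some $c>0$,
$$
\sum_\ell\Theta_{\mathbf p}(\ell,\ker\ell)=\frac1{\zeta_K(2)}\int_{|\ell|\le WM_1}\mathbb E\,\Theta_{\mathbf p}(\ell,\gamma)\,d\ell+O\bigl((WM_1)^{2d}X^{-c}\bigr).
$$
By Lemma \ref{l6}, the last sum in \eqref{jen} is at most $X^dW^{O(1)}(C_2L^{-A})^{2R}$. We take the $2R$-th root and use $W^{1/R}=e$.
\end{proof}

The next lemma is the main one.

\begin{lemma}\label{l8}
Under the hypotheses of Lemma \ref{l7}, $\Sigma(G)\ll(XY)^dL^{-A}$.
\end{lemma}

\begin{proof}
Extend the sum to all $h\in\OO$ and expand the square. For a given $b$ only $Y^dL^{-\infty}$ elements $b'$ are not coprime to it. As in \eqref{triv}, these pairs contribute $(XY)^dL^{-\infty}$. For coprime $b,b'$, the pairs $n=b'h-a$, $n'=bh-a$ are exactly the solutions of $b(n+a)=b'(n'+a)$. So the rest equals $\Sigma'+\Sigma''$, where $\Sigma''$ has $\MM$ in place of $\KK$.

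In $\Sigma''$, each of $n,n'$ determines the other up to $O(1)$ choices, and $\MM\ll H^{3d+1}Y^{-d}$. We may therefore restore the pairs with $(b,b')\ne1$ at the cost $(XY)^dL^{-\infty}$. The result is $\int|\mathcal E|^2\widehat\MM\,d\theta$. The arcs $|\theta-\theta_0|\le L^B/Y$ are covered by Lemma \ref{l3}. Outside them $\widehat\MM\ll H^{d+3}L^{-B}$, while $\int|\mathcal E|^2\ll(XY)^dL^{O(1)}$. It remains to take $B$ large and to apply Lemma \ref{l7}.
\end{proof}

Put $U=X^{1/100}$ and $\beta_0(\fl)=\ln\N\fl-\sum_{\fe\mid\fl,\,\N\fe\le U}\Lambda(\fe)$. For $\N n>U$ we have Vaughan's identity
\begin{equation}\label{vau}
\Lambda(n)=\sum_{\fm\fl=(n)}\mu(\fm)\beta_0(\fl).
\end{equation}
Fix a smooth function $\phi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\Lambda^\sharp(n)$ be the sum \eqref{vau} with the extra factor $\phi(\N\fm/U)$.

\begin{lemma}\label{l9}
For $Q=L^B$ we have $\Sigma(\vartheta\Lambda^\sharp-\Lambda_Q)\ll(XY)^dL^{30}Q^{-1/2}$.
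\end{lemma}

\begin{proof}
By \eqref{triv}, errors of size $\tau(n)^{O(1)}L^{-\infty}$ may be ignored. Let $\vartheta_r$ be the M\"obius expansion of $\vartheta$, truncated to divisors with at most $r$ prime factors. Then $|\vartheta-\vartheta_r|\le2^{-r}4^{\omega_z}$, so we may replace $\vartheta$ by $\vartheta_r$.

Regard $y=\ln\N n$ as a parameter. Then $\vartheta_r\Lambda^\sharp$ is a sum over divisors $\fd\mid n$ with $\N\fd\le X^{1/40}$, whose coefficients are $\ll L\tau(\fd)^3$. Hence
$$
\vartheta_r\Lambda^\sharp(n)=\sum_{\N\fq\le X^{1/40}}g_\fq(y)c_\fq(n),
$$
where $g_\fq$ is linear in $y$, with coefficients $\ll L^9\tau(\fq)^3/\N\fq$.

Let $\N\fq\le Q$. For fixed $y$, the number $\varphi(\fq)g_\fq(y)$ is the mean of the periodic function $\vartheta_r\Lambda^\sharp c_\fq$. On the support of $\vartheta$ we have $c_\fq=\mu(\fq)$. So this mean equals, up to $L^{-\infty}$,
$$
\mu(\fq)\prod_{\N\fp\le z}\Bigl(1-\frac1{\N\fp}\Bigr)\sum_\fm\frac{(\mu\vartheta)(\fm)}{\N\fm}\phi\Bigl(\frac{\N\fm}U\Bigr)\Bigl(y-\ln\N\fm-\sum_{\N\fe\le U}\frac{(\vartheta\Lambda)(\fe)}{\N\fe}\Bigr).
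$$
For trivial $\eta$ the series \eqref{ser} vanishes at $s=1$, with derivative $c_K^{-1}\prod_{\N\fp\le z}(1-1/\N\fp)^{-1}$. The contour shift of Lemma \ref{l1} shows that the expression above is $\mu(\fq)/c_K+L^{-\infty}$. Thus the terms with $\N\fq\le Q$ cancel $\Lambda_Q$.

Consider the other terms at $n=bh-a$. We have $y=\ln\N b+\ln\N h+O(1/X)$, so at the cost of a factor $L^2$ we may treat the $g_\fq$ as constants. Since $(n,b)=1$ and $|c_\fq(n)|\le\N(\fq,n)$, the terms with $(\fq,b)\ne1$ may be ignored. Extend the sum over $h$ to a cube of side $O(X/Y)$, expand the square, and replace each periodic function by its mean; the error saves a power of $X$. For $(\fq,b)=(\fq',b')=1$, the mean of $c_\fq(bh-a)c_{\fq'}(b'h-a)$ is $\mathbf 1_{\fq=\fq'}c_\fq(a(b-b'))$. The terms $b=b'$ contribute $X^dL^{O(1)}$. For $b\ne b'$,
$$
\sum_{\N\fq>Q}\frac{\tau(\fq)^6}{\N\fq^2}|c_\fq(a(b-b'))|\ll\tau(a(b-b'))Q^{-1/2}.
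$$
By (ii), the sum of $\tau(a(b-b'))$ over these pairs is $O(Y^{2d}L)$. The lemma follows.
\end{proof}

\begin{lemma}\label{l10}
For $\N\fp\le z$ let $\phi_\fp\colon\OO/\fp\to[0,C]$ be equal to $1$ outside the classes $0$ and $a$, and let $\overline{\phi_\fp}$ be its mean. If $\vartheta(\fm)=1$ and $\N\fm\le X^{2d/3}$, then
$$
\sum_{\substack{n\asymp X,\ \fm\mid n-a\\ \omega(n(n-a))\le r}}\ \prod_\fp\phi_\fp(n)\ll\frac{X^d}{\N\fm}\Bigl(\prod_\fp\overline{\phi_\fp}+L^{-\infty}\Bigr).
$$
\end{lemma}

\begin{proof}
For the $n$ in question the product equals
$$
\Bigl(\sum_{|S|\le r}\ \prod_{\fp\in S}\bigl(\phi_\fp(n)^{1/2}-1\bigr)\Bigr)^2 .
$$
Sum this square over all $n\equiv a\pmod\fm$ in a cube of side $O(X)$. It involves moduli of norm at most $z^{2r}=X^{o(1)}$, so by (ii) it may be replaced by its mean. It differs from $\prod\phi_\fp$ by at most $2^{-r}O(1)^{\omega_z(n(n-a))}$, which has mean $L^{-\infty}$.
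\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{t3}]
Take $A=\kappa^2+10$ and $B=2A+60$, and choose $k$ to satisfy \eqref{kk}. For $1\le i\le k$ let $\mathcal Q_i$ be the union of the $\mathcal P_j$ with $j\equiv i\pmod k$ and $L^{1/(2k)}\le j\le L^{1/k}$. Then $\sum_{\pi\in\mathcal Q_i}1/\N\pi\ge c_1\ln L$ for some $c_1=c_1(K,k)>0$. Put $\delta=\frac14\min(\kappa c_1,\frac12)$.

Call $n\asymp X$ \emph{regular} if $(\N\pi)^2\nmid\N n$ for all $\pi\in\bigcup\mathcal Q_i$, and
\begin{gather*}
\omega(n(n-a))\le r,\qquad\Lambda(n-a)=(\vartheta\Lambda)(n-a),\\
g(\N n)\le L^\delta\kappa^{\omega_z(n)},\qquad|\Lambda_Q(n-a)|+\Sg(n)\le L^\delta .
\end{gather*}
There are $X^dL^{-\infty}$ irregular $n$. This is clear except for the last two conditions. For these, note that $g(\N n)\kappa^{-\omega_z(n)}$ is majorized by a divisor-bounded multiplicative function of $\N n$ that equals $1$ at the primes up to $z$. Also $\Lambda_Q\ll2^{\omega_Q}\ln Q$ and $\Sg\ll\ln L$. So every fixed moment of these functions is $(\ln L)^{O(1)}$, and Markov's inequality applies. All the weights below are bounded by powers of $L$ and of divisor functions. By Cauchy's inequality, irregular $n$ may be removed or restored at will.

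Suppose first that $n$ has no divisor in some $\mathcal Q_i$. Apply Lemma \ref{l10} with $\fm=\OO$, taking $\phi_\fp(0)=0$ for the primes of $\mathcal Q_i$ and $\phi_\fp(0)=\kappa$ for the others. For the weight $\Lambda(n-a)$ take also $\phi_\fp(a)=0$. With any of the weights $\Lambda$, $\Lambda_Q$, $\Sg$, these $n$ contribute
$$
\ll X^dL^{\kappa-1+2\delta-\kappa c_1+o(1)}\ll X^dL^{\kappa-1-\delta}.
$$

Let $\omega_i(h)$ be the number of divisors of $h$ in $\mathcal Q_i$. Put
\begin{gather*}
F_1(n)=\sum_{\pi_1\cdots\pi_kh=n,\ \pi_i\in\mathcal Q_i}z_{\pi_1}\cdots z_{\pi_k}F_2(h),\\
F_2(h)=F(h)\prod_{i}\frac1{1+\omega_i(h)} .
\end{gather*}
Then $F_1$ vanishes on the $n$ just considered, and equals $F$ on all other regular $n$. We may therefore replace $F$ by $F_1$.

There are at most $L$ choices of the sets $\mathcal P_j$ containing $\pi_1,\dots,\pi_k$. For each choice, separate $b=\pi_1\cdots\pi_k$ from $h\asymp X/Y$ by fixing the class of $b$ modulo $q_0$ and applying Mellin inversion to $w$. Since $\sum|F_2(h)|^2\ll(X/Y)^dL^{\kappa^2}$, any function $G$ satisfies
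\begin{equation}\label{amp}
\sum_{n\equiv n_0\ (q_0)}w\Bigl(\frac nX\Bigr)F_1(n)G(n-a)\ll X^dL^{1+\kappa^2/2}\sup\Bigl(\frac{\Sigma(G)}{(XY)^d}\Bigr)^{1/2},
\end{equation}
where the supremum is over $j_1,\dots,j_k$ and $\xi$. By Lemma \ref{l9}, the function $G=\vartheta\Lambda^\sharp-\Lambda_Q$ contributes $O(X^dL^{-4})$.

It remains to treat $\vartheta(\Lambda-\Lambda^\sharp)$. For each ideal class choose an ideal $\fc$ in it, and an ideal $\fc'$ coprime to $\fc$ with $\fc\fc'=(c_0)$. By the unit theorem there is $\psi\in C_c^\infty(V^\times)$ with
$$
\sum_{\epsilon\in\OO^\times}\psi(\epsilon y)=\phi(\N y/2)-\phi(\N y).
$$
Let $M_1^d$ run over the numbers $2^jU\N\fc$, $j\ge0$. Then \eqref{vau} gives
$$
\vartheta(\Lambda-\Lambda^\sharp)(n)=\sum_{\fc}\sum_{M_1}\sum_{\substack{ml=c_0n\\ m\in\fc,\ l\in\fc'}}(\mu\vartheta)(m\fc^{-1})\psi(m/M_1)\,(\vartheta\beta_0)(l\fc'^{-1}).
$$
For $n\asymp X$ we have $l\asymp M_2=X/M_1$. Only $M_1,M_2\gg U^{1/d}$ occur, because $\beta_0(\fl)=0$ for $\N\fl\le U$. Thus there are $O(L)$ inner sums, and each is $O(L)$ times a bilinear function evaluated at $c_0n$. If $\max(M_1/M_2,M_2/M_1)\ge W$, we apply Lemma \ref{l8} with $c_0a$ in place of $a$. By \eqref{amp} these sums contribute $O(X^dL^{-2})$ in all.

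The other inner sums, evaluated at $n-a$, are together $\ll L\vartheta(n-a)\sum_{\fm\mid n-a}1$. Here $\fm$ is restricted by $\vartheta(\fm)=1$ and $\ln\N\fm=dL/2+O(R)$. By the upper bound sieve, $\sum1/\N\fm\ll R/\ln z$ over such $\fm$. Lemma \ref{l10} bounds their contribution by
$$
X^dL^{1+\delta}(\ln z)^{\kappa-2}\frac R{\ln z}\ll X^dL^{\kappa-3/2}.
$$
This proves the first assertion.

Now let $z_\pi$ be constant. Fix $h$ and the sets $\mathcal P_j$, and consider the sum over $b$ of $w(bh/X)\Lambda_Q(bh-a)$ with $bh\equiv n_0\pmod{q_0}$. Write each squarefree modulus as $\fq_0\fq_1$, with $\fq_0\mid q_0$ and $(\fq_1,q_0)=1$. We have $c_{\fq_0}(bh-a)=\mu(\fq_0)$. Apply Mitsui's theorem to $\pi_1$, after cutting its range into $L^{O(1)}$ small boxes. With total error $Y^dL^{-\infty}$, this replaces $c_{\fq_1}(bh-a)$ by its mean over the reduced classes $b$, which is $\mu(\fq_1)c_{\fq_1}(h)/\varphi(\fq_1)$. So $\Lambda_Q(bh-a)$ is replaced by
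$$
\frac1{c_K}\sum_{\N\fq_0\fq_1\le Q}\frac{\mu^2(\fq_0\fq_1)\,c_{\fq_1}(h)}{\varphi(\fq_0)\varphi(\fq_1)^2}=\Sg(h)+O\bigl(\tau(h)Q^{-1/2}\bigr).
$$
Moreover $\Sg(h)=\Sg(bh)(1+L^{-\infty})$. After summation over $h$ and the sets $\mathcal P_j$, the errors are $\ll X^dL^{2\kappa+1}Q^{-1/2}$, which is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
We use a standard mean value formula. Let $\Phi=\prod_p\Phi_p$, where $\Phi_p\ge0$ is a function on $\OO\otimes\mathbb Z_p$ with positive mean $\overline{\Phi_p}$, depending only on the ideal generated by $n$ and on $n$ modulo $q_0$. Suppose that $\Phi(n)\ll\tau(\N n)^C$. For $p\nmid q_0$ suppose that $\Phi_p(n)=1$ if $p\nmid\N n$, and $\Phi_p(n)=\kappa+O(1/p)$ if $p\parallel\N n$. Then
\begin{equation}\label{sd}
\sum_{n\in X\mathcal R}\Phi(n)\sim\frac{\vol(\mathcal R)X^d(c_KdL)^{\kappa-1}}{\Gamma(\kappa)}\prod_p\Bigl(\overline{\Phi_p}\prod_{\fp\mid p}\Bigl(1-\frac1{\N\fp}\Bigr)^{\kappa-1}\Bigr).
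\end{equation}
Indeed, fix the part of $(n)$ composed of primes dividing $q_0$. The Dirichlet series of the remaining part, twisted by a Hecke character $\eta$, is $\zeta(s,\eta)^\kappa$ times a product that converges absolutely for $\operatorname{Re}s>1/2$. The Selberg--Delange method \cite[chapter II.5]{Te} evaluates the untwisted sum. It also shows that the twisted sum is of smaller order unless $\eta$ is a power of the norm. Weyl's criterion and summation over the fixed part give \eqref{sd}.

Apply Theorem \ref{t3} to $F=1/\tau$, with $\kappa=z_\pi=1/2$, and sum over the classes $n_0$. Since $F\ge0$, we may approximate the indicator of $\mathcal R$ from both sides by smooth weights. Higher prime powers are negligible, and $\Lambda(\pi)\sim dL$. The required sum is therefore asymptotic to
$$
\frac1{dL}\sum_{n\in X\mathcal R,\ (n-a,q_0)=1}\frac{\Sg(n)}{\tau(n)} .
$$
After a constant factor is taken out, \eqref{sd} applies. The local mean at $\fp$ of $c_K\Sg(n)\mathbf 1_{(n-a,q_0)=1}/\tau(n)$ is $1$ if $\fp\mid a$, and otherwise
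$$
\frac{\N\fp-2}{\N\fp-1}+\sum_{\nu\ge1}\frac{\N\fp^{-\nu}}{\nu+1}=b_\fp .
$$
This gives the stated constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
The field $K$ of complex multiplication has class number one. Since isogenies preserve $N_p$, we may assume that the endomorphism ring is $\OO$. Deuring's theorem \cite[chapter II, \S\S9--10]{Si} gives the following for all large $p$. If $p$ is inert, then $N_p=p+1$. If $p$ splits, then $N_p=\N(\pi-1)$, where $\N\pi=p$ and $\pi$ lies in a fixed set of reduced classes modulo some $q_0$; each prime ideal has exactly one such generator. Thus every sum in the theorem is a finite combination of sums as in Theorem \ref{t3}, over $K$ with $a=-1$ and over $\mathbb Q$ with $a=1$.

For (a) take $F(n)=f(\N n)$. As in the last proof, Theorem \ref{t3} and \eqref{sd} give an asymptotic formula with a positive constant for $x/2<p\le x$. We then sum over dyadic ranges.

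For (b) and (c) take $\kappa=1$, $g=1$ and $X^d=x$. The functions $F$ will be bounded, so smooth weights suffice. The function $\Sg$ is a limit in mean of periodic functions. It is therefore enough to know the mean of $F$, with a smooth weight, in each fixed residue class.

For $F(n)=\mu(\N n)$ or $(-1)^{\Omega(\N n)}$ we have $z_\pi=-1$. The twisted Dirichlet series are $\zeta(s,\eta)^{-1}$ times absolutely convergent products, so these means are zero. This proves (b).

For (c), fix positive $u_1,\dots,u_j$. Let $F(n)$ be any function, bounded by $1$, of the numbers of prime factors of $\N n$ that exceed $x^{u_1},\dots,x^{u_j}$. Then $z_\pi=1$. Let $\fd$ be a product of large prime ideals. By (ii), the proportion of $n$ in a fixed class that are divisible by $\fd$ is $(1+o(1))/\N\fd$ for $\N\fd\le x^{1-\varepsilon}$, and is always $O(1/\N\fd)$. Prime ideals of degree $2$, and pairs of prime ideals with equal norms, are negligible. By the prime ideal theorem, the joint moments of our numbers of prime factors have the same limits as for a random rational integer up to $x$. These numbers are bounded, so the limiting laws coincide. Billingsley's theorem \cite{Bi} identifies the limit as the Poisson--Dirichlet law, and (c) follows.
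\end{proof}

\begin{thebibliography}{99}

\bibitem{Iu} V.~V.~Iudelevich, On the Karatsuba divisor problem, Izv. RAN Ser. Mat. 86:5 (2022), 169--196; arXiv:2304.03049.

\bibitem{GKI} M.~R.~Gabdullin, S.~V.~Konyagin, V.~V.~Iudelevich, Karatsuba's divisor problem and related questions, arXiv:2304.04805.

\bibitem{OA} OpenAI, The Poisson--Dirichlet law for prime predecessors, preprint, 2026, github.com/openai/math.

\bibitem{LWW} G.~L\"u, Z.~Wang, J.~Wu, On the Hardy--Littlewood--Chowla conjecture, arXiv:2610.20242.

\bibitem{Li} J.~D.~Lichtman, Improved bounds for the binary Chowla conjecture, arXiv:2611.28392.

\bibitem{Hu} S.~D.~Hughes, Two-point Chowla and multiplicative functions at shifted primes, arXiv:2612.15815.

\bibitem{Co} A.~C.~Cojocaru, Reductions of an elliptic curve with almost prime orders, Acta Arith. 119 (2005), 265--289.

\bibitem{IJ} H.~Iwaniec, J.~Jim\'enez Urroz, Orders of CM elliptic curves modulo $p$ with at most two primes, Ann. Sc. Norm. Super. Pisa (5) 9 (2010), 815--832.

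\bibitem{Po} P.~Pollack, A Titchmarsh divisor problem for elliptic curves, Math. Proc. Cambridge Philos. Soc. 160 (2016), 167--189.

\bibitem{BJ} R.~Barbulescu, F.~Jouve, ECM and the Elliott--Halberstam conjecture for quadratic fields, Acta Arith. 213 (2024).

\bibitem{Ta} T.~Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, Forum Math. Pi 4 (2016), e8.

\bibitem{HR} H.~A.~Helfgott, M.~Radziwi\l\l, Expansion, divisibility and parity, arXiv:2103.06853.

\bibitem{Pi} C.~Pilatte, Improved bounds for the two-point logarithmic Chowla conjecture, arXiv:2310.19357.

\bibitem{MR} K.~Matom\"aki, M.~Radziwi\l\l, Multiplicative functions in short intervals, Ann. of Math. 183 (2016), 1015--1056.

\bibitem{Mi} T.~Mitsui, Generalized prime number theorem, Japan. J. Math. 26 (1956), 1--42.

\bibitem{Cl} M.~D.~Coleman, A zero-free region for the Hecke $L$-functions, Mathematika 37 (1990), 287--304.

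\bibitem{Ti} E.~C.~Titchmarsh, The theory of the Riemann zeta-function, 2nd ed., Oxford, 1986.

\bibitem{IK} H.~Iwaniec, E.~Kowalski, Analytic number theory, Amer. Math. Soc., 2004.

\bibitem{Te} G.~Tenenbaum, Introduction to analytic and probabilistic number theory, 3rd ed., Amer. Math. Soc., 2015.

\bibitem{Si} J.~H.~Silverman, Advanced topics in the arithmetic of elliptic curves, Springer, 1994.

\bibitem{Bi} P.~Billingsley, On the distribution of large prime divisors, Period. Math. Hungar. 2 (1972), 283--289.

\end{thebibliography}

\end{document}
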